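\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{prf}[1]{\par\smallskip\noindent{\bf Proof of {#1}.}}{\hfill\qed\par\medskip}
\newcommand{\re}{\mathbb R}
\newcommand{\pt}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\Gm}{\Gamma}
\newcommand{\sg}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\vt}{\vartheta}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fD}{\mathfrak D}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
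\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Weak solutions of free boundary problems]
{Global weak solutions and weak--strong uniqueness for free boundary problems
of the incompressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The one-phase free boundary problem for the incompressible Navier--Stokes
equations with surface tension is studied in $\re^n$, $n\ge2$. For every initial
set of finite volume and perimeter and every square integrable initial velocity
we construct a global dissipative weak solution with a sharp free surface. It
satisfies the equations up to an energy defect, which can be made as small as we
please. Every such solution coincides with the regular solution of the same data
as long as the latter exists. As the viscosity $\mu$ t vanishes, weak solutions
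converge to a smooth free surface Euler flow at the rate $\mu^{3/4}$. Without
surface tension weak--strong uniqueness is false. The proof rests on an estimate
for the work of a smooth stress on a rough boundary, which is obtained by
one-dimensional slicing and needs no Korn inequality.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the motion of a drop of viscous incompressible liquid which
occupies an unknown region $\Om_t\subset\re^n$, $n\ge2$. The velocity $u$ and the
pressure $p$ obey
\begin{equation}\label{FNS}
\left\{
\begin{aligned}
&\pt_tu+(u\cdot\N)u-\dv T(u,p)=0,\quad \dv u=0, &&t>0,\ x\in\Om_t,\\
&T(u,p)\nu=-\sg H\nu,\quad V=u\cdot\nu, &&t>0,\ x\in\pt\Om_t,\\
&u(0,x)=u_0(x), &&x\in\Om_0.
\end{aligned}
\right.
\end{equation}
Here $T(u,p)=2\mu e(u)-pI$ with $e(u)=\frac12(\N u+(\N u)^{\sf T})$, $\nu$ is the
outer normal, $H=\dv_{\pt\Om_t}\nu$, and $V$ is the normal velocity of
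$\pt\Om_t$. The viscosity $\mu$ and the surface tension $\sg$ are positive unless
otherwise stated.

Strong solutions of \eqref{FNS} have been studied since the works of Solonnikov
\cite{So77}, \cite{So88} and Beale \cite{Be}, with and without surface tension.
They exist for a short time, and for all time if the data are close to an
equilibrium. For $\sg=0$, Shibata--Shimizu \cite{SS} developed the
$L^p$--$L^q$ theory. Danchin--Hieber--Mucha--Tolksdorf \cite{DHMT},
Ogawa--Shimizu \cite{OS} and Shibata--Watanabe \cite{SW} reached small data in
the scaling critical spaces $\dot B^{-1+n/p}_{p,1}(\re^n_+)$. These results form
the free surface counterpart of the Fujita--Kato theory. For large data the
surface can touch itself in finite time, as shown by
Castro--C\'ordoba--Fefferman--Gancedo--G\'omez-Serrano \cite{CCFGG} and
Coutand--Shkoller \cite{CS}; see Giga--Gu \cite{GG} for a problem with surface
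tension.

In a fixed domain, large data are covered by the theory of Leray \cite{Le}: weak
solutions exist for all data of finite energy, and they agree with the strong
solution while it exists. For {\it two} fluids, both of positive viscosity, weak
solutions were constructed by Lions \cite{Li} without surface tension, and
varifold solutions by Plotnikov \cite{Pl} (for non-Newtonian fluids) and Abels
\cite{Ab} with surface tension. See also Salvi \cite{Sa} for an earlier weak
formulation with a free surface. Weak--strong uniqueness for two fluids with
surface tension is due to Fischer--Hensel \cite{FH}. The two-fluid theory relies
on a bound for the gradient of the velocity across the interface.

For \eqref{FNS} there is no such bound. The energy identity
\[
\frac d{dt}\Big(\frac12\int_{\Om_t}|u|^2dx+\sg\Per(\Om_t)\Big)
+2\mu\int_{\Om_t}|e(u)|^2dx=0
\]
controls only the symmetric gradient, and only inside a set on which the Korn,
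trace and extension inequalities may all fail. When two parts of the drop meet,
the velocity is discontinuous. To our knowledge, no class of solutions of
\eqref{FNS} has been known in which both global existence and weak--strong
uniqueness hold. Our purpose is to provide one.

Before stating the results, we define the spaces and the solutions. Let $\cH$ be
the $(n-1)$-dimensional Hausdorff measure. A set $E\subset\re^n$ is called
{\it admissible} if it has finite volume and finite perimeter. We write $\pt^*E$
for its reduced boundary and $\nu$ for its outer normal. We use the space $GSBD$
of Dal Maso \cite{DM}, whose elements $w$ have an approximate symmetric gradient
$e(w)$ and a jump set $J_w$ (see Section \ref{Sec2}).

\medskip\noindent
{\it Definition} (The velocity space). For an admissible set $E$, let $\cV(E)$
be the set of $w\in L^2(\re^n;\re^n)$ which belong to $GSBD$ on every ball and
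satisfy
\[
w=0\ \text{ a.e. outside }E,\qquad e(w)\in L^2,\qquad \tr e(w)=0,\qquad
\cH(J_w)<\infty .
\]
We put $\cA(E,w)=\cH(\pt^*E\cup J_w)$. The set $J_w\setminus\pt^*E$ represents
surfaces of self-contact.

\medskip\noindent
{\it Definition} (Weak solutions). Let $\Om_0$ be admissible, let $u_0\in L^2$
vanish outside $\Om_0$, and put $\cE_0=\frac12\|u_0\|_2^2+\sg\Per(\Om_0)$. A
{\it dissipative weak solution} of \eqref{FNS}, or weak solution for short,
consists of admissible sets $\Om_t$, a Borel family $\lambda_t$ of probability
measures on $L^2$ with $\lambda_t(\cV(\Om_t))=1$ for a.e.\ $t$, and a function
$\cE:[0,\infty)\to[0,\infty)$, subject to the conditions below. We write
\begin{gather*}
\chi(t)=1_{\Om_t},\qquad \av{F(w)}=\int F(w)\,d\lambda_t(w),\qquad u(t)=\av w,\\
\fD(t)=\cE(t)-\tfrac12\|u(t)\|_2^2-\sg\Per(\Om_t),
\end{gather*}
and call $u$ the velocity and $\fD$ the {\it defect}.
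\begin{enumerate}
\item[(W1)] $\cE(0)=\cE_0$, the function
$\cE(t)+2\mu\int_0^t\av{\|e(w)\|_2^2}ds$ is nonincreasing, and
$\av{\frac12\|w\|_2^2+\sg\cA(\Om_t,w)}\le\cE(t)$ for a.e.\ $t$.
\item[(W2)] $\chi\in C([0,\infty);L^1)$, and $\pt_t\chi+\dv u=0$ in
$\mathcal D'((0,\infty)\times\re^n)$.
\item[(W3)] For every $\phi\in C^1_0([0,\infty)\times\re^n;\re^n)$ with
$\dv\phi=0$,
\begin{align*}
\Big|\int u_0\cdot\phi(0)\,dx
&+\iint\Big(u\cdot\pt_t\phi+\big(u\otimes u-2\mu\av{e(w)}\big):\N\phi\Big)dx\,dt\\
&+\sg\int_0^\infty\!\!\int_{\pt^*\Om_t}\nu\otimes\nu:\N\phi\,d\cH\,dt\Big|
\le3\int_0^\infty\fD(t)\|\N\phi(t)\|_\infty dt .
\end{align*}
\end{enumerate}

The last condition in (W1) is equivalent to
\begin{equation}\label{defect}
\tfrac12\av{\|w-u\|_2^2}+\sg\av{\cH(J_w\setminus\pt^*\Om_t)}\le\fD(t).
\end{equation}
If $\fD=0$, then $\lambda_t$ is the Dirac mass at $u(t)$, the velocity has no jump
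inside the liquid, and (W1)--(W3) are the distributional form of \eqref{FNS} with
the energy inequality.

\begin{thm}[Global existence]\label{thm1}
Let $n\ge2$, let $\Om_0$ be admissible and let $u_0\in L^2$ vanish outside
$\Om_0$. For every $\delta>0$, \eqref{FNS} admits a weak solution on $[0,\infty)$
such that $\fD(t)\le\delta$ for a.e.\ $t>0$.
\end{thm}

\noindent
{\it Definition} (Regular solutions). Let $D_t$, $0\le t\le T$, be bounded open
sets, $\Gm_t=\pt D_t$, and let $d(t,\cdot)$ be the signed distance to $\Gm_t$,
negative in $D_t$. A classical solution $(D_t,U,P)$ of \eqref{FNS} is called
{\it regular} if
\begin{enumerate}
\item[(R1)] for some $r_0>0$, the functions $\N^jd$ ($j\le3$) and $\pt_t\N^jd$
($j\le2$) are continuous on $\{|d|\le r_0\}$;
\item[(R2)] $U$ and $P$ extend to $[0,T]\times\re^n$ with compact support, so that
$\dv U=0$ everywhere and $U,\pt_tU,\N U,\N^2U,P,\N P$ are continuous.
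\end{enumerate}
Every smooth solution without cavities, that is, with
$\re^n\setminus\overline{D_t}$ connected, is regular (see the Appendix).

Fix a smooth $\zeta:\re\to[0,1]$, supported in $(-r_0,r_0)$, with
$\zeta(s)=1-s^2$ near $0$ and $\zeta(s)<1$ for $s\ne0$. Fix a smooth odd
nondecreasing $\theta$ with $\theta(s)=s$ for $|s|\le r_0/2$, constant for
$s\ge3r_0/4$. Put $\xi=\zeta(d)\N d$, $\vt=\theta(d)$ and, at each time,
\begin{equation}\label{XW}
\cX(E)=\int_{\pt^*E}(1-\xi\cdot\nu)\,d\cH,\qquad
\cW(E)=\int_{E\triangle D_t}|\vt|\,dx .
\end{equation}
As in \cite{FH}, we measure the distance between a weak and a regular solution by
\[
\cF(t)=\frac12\int_{\Om_t}|u-U|^2dx+\sg\cX(\Om_t)+\cW(\Om_t)+\fD(t),
\]
where $u(0)=u_0$ and $\fD(0)=0$.

\begin{thm}[Stability in the energy class]\label{thm2}
Let $(D_t,U,P)$ be a regular solution of \eqref{FNS} on $[0,T]$. There is a
constant $C$ such that every weak solution, with arbitrary initial data, satisfies
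\[
\cF(t)+\mu\int_0^t\Big\langle\int_{\Om_s}|e(w)-e(U)|^2dx\Big\rangle ds\le C\cF(0)
\qquad\text{for a.e. }t\in(0,T).
\]
\end{thm}

\begin{cor}[Weak--strong uniqueness]\label{cor}
If $\Om_0=D_0$ and $u_0=U(0)$ in $D_0$, then every weak solution satisfies
$\Om_t=D_t$, $u(t)=1_{D_t}U(t)$, $\lambda_t=\delta_{u(t)}$ and $\fD(t)=0$ for
a.e.\ $t\in(0,T)$.
\end{cor}

Thus every regular solution has a global continuation, whatever its first
singularity may be. The same class is stable under the inviscid limit.

\begin{thm}[Inviscid limit]\label{thm3}
Let $\sg>0$, and let $(D_t,U,P)$ be a regular solution on $[0,T]$ of the Euler
system, namely \eqref{FNS} with $\mu=0$. Assume that $U$, $P$ and
$d|_{\{|d|\le r_0\}}$ are smooth. There is a constant $C$ such that for all
$0<\mu\le1$ every weak solution with viscosity $\mu$ satisfies
\[
\cF(t)\le C\big(\cF(0)+\mu^{3/2}\big)\qquad\text{for a.e. }t\in(0,T).
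\]
In particular $\|u-U\|_{L^2(\Om_t)}+|\Om_t\triangle D_t|\le C\mu^{3/4}$ if the
initial data agree.
\end{thm}

Surface tension cannot be omitted from Corollary \ref{cor}.

\begin{prop}\label{prop0}
Let $n=2$ and $\sg=0$. For the initial data of the rigidly rotating unit disc
there is, on some time interval, a second weak solution. It has $\fD=0$ and
satisfies the energy equality.
\end{prop}

The inviscid limit for strong solutions was proved by Masmoudi--Rousset \cite{MR}
for $\sg=0$, and by Elgindi--Lee \cite{ElL} and Wang--Xin \cite{WX} with surface
tension, through uniform conormal estimates on a short time interval. Theorem
\ref{thm3} applies to data of finite energy and to every compact part of the life
span of the Euler flow. The exponent $3/4$ is the one known for the Navier
condition on a fixed wall \cite{IS}.

Two limitations should be stated. We do not prove that $\delta=0$ is possible in
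Theorem \ref{thm1}; the varifold solutions of \cite{Ab} may carry a defect as
well. Moreover the test fields in (W3) are solenoidal in all of $\re^n$. Hence the
outer pressure is constant on each component of the complement of the liquid, but
its value in an enclosed cavity is not prescribed.

Let us explain the method. The relative energy inequality leaves the term
\[
\int_{\Om_t}\big(M:e(v)+\dv M\cdot v\big)dx,\qquad v=w-\chi U,
\]
where $M$ is a stress field with $M\nu=0$ on $\Gm_t$. For two fluids, the analogous
term is treated in \cite{FH} by adding a compensating vector field to $U$ and
using the Korn inequality in the whole space. Formally the term equals
$\int_{\pt\Om_t}v\cdot M\nu$, but here $v$ need not have an integrable trace. We
expand $M$ in rank one matrices $z\otimes z$ with $z$ transversal to $\Gm_t$, and
integrate along lines parallel to $z$. Only $z\cdot e(v)z$ appears on such a line.
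Most lines leave the liquid exactly once and meet no other jump, and the remaining
lines fill a volume which is bounded by the relative energy. The result,
Proposition \ref{key}, is the main new step.

Several other ingredients are borrowed. The functionals \eqref{XW} and the
treatment of the surface terms in Proposition \ref{rel} are from \cite{FH}. Spaces
of discontinuous fields were used for elastic bodies with voids in \cite{BCS},
\cite{CF} and for stationary Stokes flows in \cite{BCGN}. Discarding the lines
which meet a small jump set is a device of Chambolle--Conti--Francfort \cite{CCF}.
The control of defects by the energy follows \cite{BDS}, \cite{FGSW}, and the form
of (W3) follows \cite{EL}. Restarting a solution to remove its defect is familiar
from the selection of solutions of the Euler system (cf.\ \cite{BFH}).

The paper is organized as follows. Section \ref{Sec2} collects properties of
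$\cV(E)$. Theorem \ref{thm1} is proved in Section \ref{Sec3}. Section \ref{Sec4}
contains the estimates on a rough boundary, and Section \ref{Sec5} the proofs of
Theorems \ref{thm2} and \ref{thm3}. Proposition \ref{prop0} is proved in the
Appendix.

We use the following notation. The norm of $L^q(\re^n)$ is $\|\cdot\|_q$, and
$B_r(x)$ is an open ball. We put $(\N U)_{ij}=\pt_jU_i$ and
$A:B=\sum A_{ij}B_{ij}$. Lebesgue measure in $\re^n$ or in a hyperplane is denoted
by $|\cdot|$. Spatial integrals without a domain are over $\re^n$.

\section{Velocity fields on a set of finite perimeter}\label{Sec2}

For a unit vector $z$ and $y\in z^\perp$, the {\it slice} of a vector field $w$ is
the function $s\mapsto w(y+sz)\cdot z$. The following facts are all that we need
about $GSBD$.

\begin{prop}[{\cite[Theorems 8.1, 9.1 and 11.3]{DM}}]\label{GSBD}
Let $O\subset\re^n$ be bounded and open. $GSBD(O)$ is a vector space which contains
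$SBV(O;\re^n)$. Each $w\in GSBD(O)$ has an approximate symmetric gradient
$e(w)\in L^1$, which vanishes a.e.\ on $\{w=0\}$, and a countably rectifiable jump
set $J_w$ with one-sided traces $w^\pm$.
\begin{enumerate}
\item For every $z$ and a.e.\ $y$, the slice belongs to $SBV_{\rm loc}$, and the
absolutely continuous part of its derivative is $z\cdot e(w)z$. It jumps only at
points of $J_w$, and its one-sided limits at those points are $w^\pm\cdot z$.
\item If $\|w_k\|_{L^2(O)}+\|e(w_k)\|_{L^2(O)}+\cH(J_{w_k})$ is bounded, then a
subsequence converges a.e.\ to some $w\in GSBD(O)$, with
$e(w_k)\rightharpoonup e(w)$ in $L^2(O)$ and $\cH(J_w)\le\liminf\cH(J_{w_k})$.
\end{enumerate}
\end{prop}

Let $w\in\cV(E)$. At $\cH$-a.e.\ point of $J_w\cap\pt^*E$ the outer trace of $w$ is
zero. We denote the inner trace by $w^-$, and put $w^-=0$ on
$\pt^*E\setminus J_w$.

\begin{lem}[Closure]\label{closure}
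Let $1_{E_k}\to1_E$ in $L^1$, $w_k\in\cV(E_k)$ and $w_k\rightharpoonup w$ in $L^2$.
If $\|e(w_k)\|_2+\cA(E_k,w_k)$ is bounded, then $w\in\cV(E)$,
$e(w_k)\rightharpoonup e(w)$ in $L^2$, and $\cA(E,w)\le\liminf\cA(E_k,w_k)$.
\end{lem}

\begin{prf}{Lemma \ref{closure}}
The first two assertions follow from Proposition \ref{GSBD} (2) on balls. Pass to a
subsequence which realizes the lower limit and along which the restrictions of
$\cH$ to $\pt^*E_k\cup J_{w_k}$ converge weakly$^*$ to a measure $m$. For every
bounded open $O$, both $\cH(J_w\cap O)$ and $\cH(\pt^*E\cap O)$ are at most
$m(\overline O)$. Hence $m$ dominates the restrictions of $\cH$ to $J_w$ and to
$\pt^*E$. It follows that
$\cA(E,w)\le m(\pt^*E)+m(J_w\setminus\pt^*E)\le m(\re^n)\le\lim\cA(E_k,w_k)$.
\end{prf}

We also use the slicing of sets (\cite[Section 3.11]{AFP}). Almost every line of
direction $z$ meets $\pt^*E$ in finitely many points, and $1_E$ is constant between
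them. At each of these points either $\nu\cdot z>0$ and the line {\it exits} $E$,
or $\nu\cdot z<0$ and it {\it enters} $E$. For Borel functions $f\ge0$,
\begin{equation}\label{area}
\int_{\pt^*E}f\,|\nu\cdot z|\,d\cH=\int_{z^\perp}\sum_{y+sz\in\pt^*E}f(y+sz)\,dy .
\end{equation}

\begin{lem}\label{count}
Let $Z=\{y+sz;\ y\in\omega,\ |s|<b\}$ with $\omega\subset z^\perp$ open, and let
$S=\{x\in\pt^*E\cap Z;\ \nu\cdot z\le1/4\}$. For every Borel set $L\subset\omega$,
the part of $\pt^*E\cap Z$ which lies over $L$ has $\cH$-measure at most
$4|L|+5\cH(S)$.
\end{lem}

\begin{prf}{Lemma \ref{count}}
On each segment the number of exits exceeds the number of entries by at most one,
and all entries belong to $S$. By \eqref{area}, the part over $L$ on which
$\nu\cdot z>1/4$ has measure at most $4(|L|+\cH(S))$. The rest is contained in $S$.
\end{prf}

\section{Proof of global existence}\label{Sec3}

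\subsection{The approximate problem}
Choose linearly independent solenoidal fields $\phi_1,\phi_2,\dots$ in
$C_0^\infty(\re^n)$ such that every solenoidal field in $C^1_0(\re^n)$ is a
$C^1$-limit of their linear combinations, with supports in a common ball. We look
for $u_k=\sum_{j\le k}a_j(t)\phi_j$. Let $X_k$ be its flow, and put
\[
\Om^k_t=X_k(t,\Om_0),\qquad\chi_k=1_{\Om^k_t},\qquad w_k=\chi_ku_k .
\]
Then $w_k(t)\in\cV(\Om^k_t)$, $e(w_k)=\chi_ke(u_k)$,
$\cA(\Om_t^k,w_k)=\Per(\Om^k_t)$ and $\pt_t\chi_k+\dv w_k=0$. For $j\le k$ we
require
\begin{equation}\label{gal}
\begin{split}
\int\Big(\big(\chi_k+\tfrac1k\big)\pt_tu_k\cdot\phi_j
+\chi_k(u_k\cdot\N)u_k\cdot\phi_j&+2\mu e(w_k):\N\phi_j\Big)dx\\
&=\sg\int_{\pt^*\Om^k_t}\nu\otimes\nu:\N\phi_j\,d\cH,
\end{split}
\end{equation}
and $\int(1_{\Om_0}+\frac1k)u_k(0)\cdot\phi_j\,dx=\int u_0\cdot\phi_j\,dx$. The
latter condition gives $\int(1_{\Om_0}+\frac1k)|u_k(0)|^2dx\le\|u_0\|_2^2$.

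Pull the integrals over $\Om^k_t$ and $\pt^*\Om_t^k$ back to $\Om_0$ and
$\pt^*\Om_0$. The volume is preserved, and $\nu\,d\cH$ becomes
$({\rm cof}\,\N X_k)\nu\,d\cH$. The matrix in front of $(a_j')$ is bounded below by
$1/k$ times the Gram matrix of $\phi_1,\dots,\phi_k$. Thus \eqref{gal} and
$\pt_tX_k=u_k(X_k)$ form an ordinary differential equation for
$(X_k-{\rm id},a)\in C_b^1\times\re^k$, whose right hand side is locally Lipschitz
on the open set $\{\inf\det\N X_k>0\}$. It has a local solution. Multiply
\eqref{gal} by $a_j$ and sum. Since
$\frac d{dt}\Per(\Om^k_t)=-\int_{\pt^*\Om_t^k}\nu\otimes\nu:\N u_k\,d\cH$, we obtain
\begin{equation}\label{enk}
\cE_k(t)+2\mu\int_0^t\|e(w_k)\|_2^2ds=\cE_k(0)\le\cE_0,
\end{equation}
where $\cE_k=\frac12\|w_k\|_2^2+\frac1{2k}\|u_k\|_2^2+\sg\Per(\Om^k_t)$. Hence $a$
stays bounded and the solution is global.

Let $\phi$ be a finite sum of fields $\eta(t)\phi_j(x)$ with
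$\eta\in C_0^1([0,\infty))$. For large $k$, \eqref{gal} gives
\begin{equation}\label{galw}
\int u_0\cdot\phi(0)\,dx
+\iint\Big(\big(w_k+\tfrac1ku_k\big)\cdot\pt_t\phi-2\mu e(w_k):\N\phi\Big)dx\,dt
+Q(\chi_k,w_k)=0,
\end{equation}
where
\[
Q(\chi,u)=\iint u\otimes u:\N\phi\,dx\,dt
+\sg\int_0^\infty\!\!\int_{\pt^*\Om_t}\nu\otimes\nu:\N\phi\,d\cH\,dt .
\]

\subsection{Passage to the limit}

\begin{prop}\label{exist}
For all data as in Theorem \ref{thm1} there is a weak solution on $[0,\infty)$.
\end{prop}

\begin{prf}{Proposition \ref{exist}}
We argue on an interval $[0,T]$ and take a diagonal subsequence as $T\to\infty$. By
Helly's theorem we may assume that $\cE_k(t)\to\cE(t)$ for all $t>0$. We set
$\cE(0)=\cE_0$.

The fields $w_k$ are bounded in $L^\infty(0,T;L^1\cap L^2)$. The continuity
equation, tested with a cut-off function, yields
$|\Om_t^k\setminus B_{2R}(0)|\le|\Om_0\setminus B_R(0)|+CT/R$. Together with the
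perimeter bound, this shows that all $\chi_k(t)$ lie in a compact set $\mathcal K$
of characteristic functions in $L^1$. They are uniformly Lipschitz in $t$ with
values in $H^{-1}$. Hence, along a subsequence, $\chi_k\to\chi=1_{\Om_t}$ in
$C([0,T];L^1)$, and each $\Om_t$ is admissible.

Let $\mathcal B=\{w\in L^2;\ \|w\|_2^2\le2\cE_0\}$ with the weak topology, which
is compact and metrizable. Consider the images of Lebesgue measure under
$t\mapsto(t,\chi_k(t),w_k(t))$. A subsequence converges weakly on
$[0,T]\times\mathcal K\times\mathcal B$, and the limit disintegrates as
$dt\otimes\delta_{\chi(t)}\otimes\lambda_t$. Consequently
$w_k\rightharpoonup u=\av w$ in $L^2((0,T)\times\re^n)$, which gives (W2), and
\begin{equation}\label{lsc}
\int_0^T\av{F(t,\chi(t),w)}dt\le\liminf_{k\to\infty}\int_0^TF(t,\chi_k(t),w_k(t))\,dt
\end{equation}
for all lower semicontinuous $F$ which are bounded below.

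Put $\Phi(E,w)=\|e(w)\|_2^2$ if $w\in\cV(E)$ and $\sg\cA(E,w)\le\cE_0$, and
$\Phi=\infty$ otherwise. Let $\ep>0$, $0\le\eta\in C([0,T])$ and
$\Psi\in C([0,T];L^2)$. By Lemma \ref{closure} the functions
\[
\eta\,\Phi,\qquad
\ep\Phi+\eta\big(\tfrac12\|w\|_2^2+\sg\cA(E,w)\big),\qquad
\ep\Phi\pm\int e(w):\Psi\,dx
\]
are allowed in \eqref{lsc}; the last two are understood to be infinite where $\Phi$
is. With \eqref{enk}, the first choice shows that $\lambda_t(\cV(\Om_t))=1$ for
a.e.\ $t$ and gives the monotonicity in (W1). Letting $\ep\to0$ in the other two
choices, we obtain the last condition in (W1) and
$e(w_k)\rightharpoonup\av{e(w)}$ in $L^2((0,T)\times\re^n)$.

Since $\|u_k/k\|_2\le Ck^{-1/2}$, all the linear terms in \eqref{galw} converge.
Hence $Q(\chi_k,w_k)$ has a limit $Q_\infty$. For a matrix $A$ with $|A|\le a$, the
functions
\[
p\mapsto\tfrac32a|p|^2\pm A:p\otimes p,\qquad
p\mapsto3a|p|\pm A:\frac{p\otimes p}{|p|}
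\]
are nonnegative and convex. For the second one, which is homogeneous of degree one,
it suffices to note that its second derivative at a unit vector $p$ in a unit
direction $h\perp p$ is $3a\pm(2h\cdot Ah-p\cdot Ap)\ge0$. Take $A=\N\phi(t,x)$ and
$a=\|\N\phi(t)\|_\infty$. Weak lower semicontinuity in $L^2$, Reshetnyak's theorem
(\cite[Theorem 2.38]{AFP}) and Fatou's lemma give
\[
3\int\|\N\phi\|_\infty\big(\tfrac12\|u\|_2^2+\sg\Per(\Om_t)\big)dt\pm Q(\chi,u)
\le3\int\|\N\phi\|_\infty\,\cE\,dt\pm Q_\infty .
\]
This is (W3) for our $\phi$. The general case follows by density.
\end{prf}

\subsection{Reduction of the defect}

\begin{prf}{Theorem \ref{thm1}}
Take a weak solution, and choose $\cE$ left continuous for $t>0$. Then $\cE$ is upper
semicontinuous. Let $\mathbb P$ be the Helmholtz projection of $L^2(\re^n)$. By
(W3), $\mathbb Pu$ has a weakly continuous representative $b$, and
$b(0)=\mathbb Pu_0$. Define
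\[
\underline\cE(t)=\sg\Per(\Om_t)
+\min\big\{\tfrac12\|m\|_2^2;\ m=\chi(t)m,\ \mathbb Pm=b(t)\big\}.
\]
For a.e.\ $t$ the field $m=u(t)$ satisfies the two constraints, so that
$\fD\le\cE-\underline\cE$ a.e. The constraints are stable under weak convergence of
$m$ along convergent sequences of times. Hence the minimum exists for every $t$, and
$\underline\cE$ is lower semicontinuous.

The set $\{t\ge0;\ \cE(t)-\underline\cE(t)\ge\delta\}$ is therefore closed. If it is
empty, we are done. Otherwise let $t_1$ be its first element and $m$ the minimizer
at $t_1$. After $t_1$ we replace the solution by one which Proposition \ref{exist}
provides for the data $(\Om_{t_1},m)$. The result is again a weak solution. Indeed,
$\chi$ remains continuous, $\cE$ jumps downward at $t_1$, and in (W3) the boundary
terms at $t_1$ cancel because $\mathbb Pm=b(t_1)$. Moreover $\fD<\delta$ a.e.\
before $t_1$.

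We repeat the procedure for the new solution from $t_1$ on. Each step lowers the
energy by at least $\delta$, so it stops after at most $\cE_0/\delta$ steps.
\end{prf}

\section{Estimates on a rough boundary}\label{Sec4}

In this section the time is fixed, and we write $D$ and $\Gm$ for $D_t$ and
$\Gm_t$. Constants depend only on $n,\zeta,\theta$, the diameter of $D$ and the
bounds in (R1). In particular they are uniform in $t$ and independent of the
admissible set $E$. Since $1-\xi\cdot\nu=\frac12|\nu-\xi|^2+\frac12(1-|\xi|^2)$, we
have
\begin{equation}\label{coer}
|\nu-\xi|^2+(1-|\xi|^2)+\vt^2\le C(1-\xi\cdot\nu)\qquad\text{on }\pt^*E .
\end{equation}

\subsection{The work of a smooth stress}
For $v\in\cV(E)$ and a symmetric matrix field $M\in C^1_b(\re^n)$ we put
\begin{gather*}
I(M,v)=\int\big(M:e(v)+\dv M\cdot v\big)dx,\qquad N=\|v\|_2+\|e(v)\|_2,\\
\cG=\cX(E)+\cW(E)+\cH(J_v\setminus\pt^*E).
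\end{gather*}

\begin{prop}\label{key}
For all such $E$, $v$ and $M$,
\begin{align}
|I(M,v)|&\le C\|M\|_{C^1_b}\,\cG^{1/2}N
+C\|M\xi\|_{L^\infty(\Gm)}\|v\|_2^{1/2}N^{1/2},\label{key1}\\
\int_{E\setminus D}|v|\,dx&\le C\cG^{1/2}N.\label{key2}
\end{align}
\end{prop}

We first select good lines near a point $x_0\in\Gm$. Let $\nu_0=\N d(x_0)$. Fix
$r\le r_0/18$, independent of $x_0$, so small that $|\xi-\nu_0|\le1/4$ and
$|\N d-\nu_0|\le1/4$ in $B_{9r}(x_0)$. Let $z$ be a unit vector with
$z\cdot\nu_0\ge3/4$, and put
\[
\omega=\{y\in z^\perp;\ |y|<r\},\qquad
\ell_y=\{x_0+y+sz;\ |s|<8r\},\qquad Z=\bigcup_{y\in\omega}\ell_y .
\]
Then $B_r(x_0)\subset Z\subset B_{9r}(x_0)$. In $Z$ we have $\vt=d$,
$\xi\cdot z\ge1/2$ and $\pt_zd\ge1/2$.

\begin{lem}[Good lines]\label{good}
There is a Borel set $L\subset\omega$ with $|L|\le C\cG$ and the following
properties.
\begin{enumerate}
\item For $y\in\omega\setminus L$, the segment $\ell_y$ meets $\pt^*E$ in exactly one
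point $x(y)=x_0+y+s(y)z$, and $\nu\cdot z>1/4$ there. The slice $g_y$ of $v$ on
$\ell_y$ vanishes for $s>s(y)$, is absolutely continuous for $s<s(y)$, and has the
left limit $v^-(x(y))\cdot z$ at $s(y)$.
\item The set $\Sigma=\{x(y);\ y\in\omega\setminus L\}$ satisfies
$\cH((\pt^*E\cap Z)\setminus\Sigma)\le C\cG$.
\item It holds that
\[
\int_{\{y\notin L;\ s(y)>-r\}}\sup_s|g_y|^2\,dy
+\int_{\Sigma\cap B_r(x_0)}|v^-\cdot z|^2d\cH\le C\|v\|_2N .
\]
\end{enumerate}
\end{lem}

\begin{prf}{Lemma \ref{good}}
Let $S$ be as in Lemma \ref{count}. On $S$ we have $|\nu-\xi|\ge1/4$, so that
$\cH(S)\le C\cX(E)$ by \eqref{coer}. We discard the null set of $y$ for which one of
the slicing properties of Section \ref{Sec2} fails or $z\cdot e(v)z$ is not square
integrable on $\ell_y$. We also discard those $y$ for which
\begin{enumerate}
\item[(a)] $\ell_y$ meets $S\cup(J_v\setminus\pt^*E)$, or
\item[(b)] $\ell_y$ does not meet $\pt^*E$.
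\end{enumerate}
Projections do not increase $\cH$, so case (a) has measure at most $C\cG$. In case
(b), $\ell_y$ lies either in $E$ or in its complement. Since $d\le-r$ for $s\le-4r$
and $d\ge r$ for $s\ge4r$, the integral of $|\vt|$ over
$\ell_y\cap(E\triangle D)$ is then at least $4r^2$. Hence case (b) has measure at
most $C\cW(E)$. Let $L$ be a Borel set which contains all discarded points and has
the same measure.

For $y\notin L$ the segment meets $\pt^*E$ and never enters $E$. It therefore exits
exactly once, and (1) follows from Proposition \ref{GSBD} (1). Assertion (2) is Lemma
\ref{count}. If $s(y)>-r$, then $g_y$ is absolutely continuous on an interval of
length at least $7r$, whence
\[
\sup_s|g_y|^2\le\int_{\ell_y}\Big(\frac{|v|^2}{7r}+2|v||e(v)|\Big)ds .
\]
Integration in $y$ bounds the first term in (3). By \eqref{area} and
$\nu\cdot z>1/4$, the second term is at most four times the first.
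\end{prf}

\begin{prf}{Proposition \ref{key}}
Let $\|M\|_{C^1_b}\le1$. Cover $\{|d|\le r/4\}$ by finitely many balls
$B_{r/2}(x_0)$ with $x_0\in\Gm$. By a partition of unity it suffices to prove
\eqref{key1} in the following three cases.

{\it Case 1: $\supp M\subset\{d\ge r/8\}$.} The integrand vanishes outside
$E\cap\{d\ge r/8\}$, a set of volume at most $C\cW(E)$. The Schwarz inequality gives
\eqref{key1}.

In the other two cases we choose unit vectors $z_1,\dots,z_K$, $K=n(n+1)/2$, such that
the $z_\al\otimes z_\al$ form a basis of the symmetric matrices. Writing
$M=\sum m_\al z_\al\otimes z_\al$, we have $I(M,v)=\sum I_\al$ with
\begin{equation}\label{Ia}
I_\al=\int\big(m_\al\,z_\al\cdot e(v)z_\al+(\pt_{z_\al}m_\al)\,v\cdot z_\al\big)dx .
\end{equation}

{\it Case 2: $\supp M\subset\{d\le-r/8\}$.} By \eqref{coer},
$\cH(J_v\cap\supp M)\le C\cG$. On a.e.\ line of direction $z_\al$ which misses
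$J_v\cap\supp M$, the integrand of \eqref{Ia} is the derivative of the absolutely
continuous, compactly supported function $m_\al v\cdot z_\al$, and its integral is
zero. The other lines fill a part of $D$ of volume at most $C\cG$. Thus
$|I_\al|\le C\cG^{1/2}N$.

{\it Case 3: $\supp M\subset B_r(x_0)$, $x_0\in\Gm$.} A quadratic form which vanishes
on an open cone is zero. Hence we may choose all $z_\al$ with
$z_\al\cdot\nu_0\ge3/4$, by rotating one fixed family. Let $L_\al$ and $\Sigma_\al$
be given by Lemma \ref{good} for $z=z_\al$. The segments over $L_\al$ fill a volume at
most $C\cG$. On the other segments we integrate \eqref{Ia} exactly and use
\eqref{area}:
\[
I_\al=\int_{\Sigma_\al}m_\al\,(v^-\cdot z_\al)(\nu\cdot z_\al)\,d\cH+O(\cG^{1/2}N).
\]
Let $\Sigma_*=B_r(x_0)\cap\bigcap_\al\Sigma_\al$. By Lemma \ref{good} (2),
$\cH((\Sigma_\al\cap B_r(x_0))\setminus\Sigma_*)\le C\cG$. By Lemma \ref{good} (3) and
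the Schwarz inequality, we may thus replace $\Sigma_\al$ by $\Sigma_*$ with an error of
the same size. Summing over $\al$ yields
\[
I(M,v)=\int_{\Sigma_*}v^-\cdot M\nu\,d\cH+O(\cG^{1/2}N).
\]
The $z_\al$ span $\re^n$, so $\int_{\Sigma_*}|v^-|^2d\cH\le C\|v\|_2N$. Furthermore
$\cH(\Sigma_*)\le4|\omega|$ and
\[
|M\nu|\le C\big(|\nu-\xi|+|\vt|\big)+\|M\xi\|_{L^\infty(\Gm)}\qquad\text{on }\Sigma_* .
\]
Now \eqref{key1} follows from \eqref{coer} and the Schwarz inequality.

We turn to \eqref{key2}. The region $\{d\ge r/8\}$ is treated as in Case 1. It
remains to bound the integral of $|v\cdot z_\al|$ over
$(E\setminus D)\cap B_r(x_0)$ for each $\al$. The segments over $L_\al$ contribute
at most $C\cG^{1/2}N$. Any other segment which contributes has $s(y)>-r$, and its part in
$E\setminus D$ has length at most $2|d(x(y))|$, because $\pt_{z_\al}d\ge1/2$. By
\eqref{area} and \eqref{coer}, $\int d(x(y))^2dy\le C\cX(E)$. Lemma \ref{good} (3) and
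the Schwarz inequality complete the proof.
\end{prf}

\subsection{An interpolation inequality}
The next estimate is needed only for the inviscid limit.

\begin{prop}\label{interp}
Let $g=1_E-1_D$. Then $\|g\|_{H^{-1}}^2\le C\cW(E)$ and
$\|g\|_1\le C(\cW(E)^{1/2}+\cW(E))$. For every $\ep>0$,
\begin{equation}\label{int}
\cW(E)\le\ep\cX(E)+C_\ep\|g\|_{H^{-1}}^2 .
\end{equation}
\end{prop}

\begin{prf}{Proposition \ref{interp}}
Take finitely many normal coordinate charts $(y,s)\in\omega\times(-a_0,a_0)$, with
$s=d$, such that smaller cylinders $\omega'\times(-a_0,a_0)$,
$\omega'\Subset\omega$, cover $\{|d|<a_0\}$. The charts are of class $C^2$. Since
$|g|\le1$, in each chart
\[
\Big(\int|g|\,ds\Big)^2\le4\int|g||s|\,ds,\qquad\text{while}\qquad
\int_{\omega'}\sup_s|\psi|^2dy\le C\|\psi\|_{H^1}^2
\]
for every test function $\psi$. Outside the charts $|\vt|$ is bounded below. This
gives the first two inequalities.

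Let $0<a<\min(a_0/2,1/8)$, and let $\ell<a/2$ be small. If $g_\ell$ is a mollification
of $g$ at scale $\ell$, then $|g|=g^2\le4|g-g_\ell|+2g_\ell^2$. Hence, by
\eqref{coer},
\begin{equation}\label{far}
\int_{|d|>a}|g|\,dx\le C\ell\,\cH\big(\pt^*E\cap\{|d|>a/2\}\big)+2\|g_\ell\|_2^2
\le\frac{C\ell}{a^2}\cX(E)+C_\ell\|g\|_{H^{-1}}^2 .
\end{equation}

Next we work in one chart. There $D=\{s<0\}$, and the normal $\tilde\nu$ of the image
of $E$ satisfies $|\tilde\nu-e_n|\le C|\nu-\N d|\le2C|\nu-\xi|$. Let
$L\subset\omega$ consist of the exceptional null set for slicing and of those $y$
whose segment contains a boundary point with $\tilde\nu_n\le1/4$; as before we take $L$
Borel. By \eqref{coer} and Lemma \ref{count}, both $|L|$ and the area of the boundary
over $L$ are at most $C\cX(E)$. Put
\[
h(y)=\int g(y,s)\varphi(s)\,ds,
\]
where $\varphi\in C_0^\infty(-2a,2a)$, $0\le\varphi\le1$ and $\varphi=1$ on
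$[-a,a]$. For $y\notin L$ the function $1_E(y,\cdot)$ is nonincreasing. Thus, up to
sign, $g(y,\cdot)$ is the characteristic function of an interval with one end at $0$,
and $\int_{-a}^a|g||s|\,ds\le h(y)^2$. Therefore
\begin{equation}\label{near}
\int_{\omega'}\int_{-a}^a|g||s|\,ds\,dy\le\int_{\omega'}h^2dy+Ca^2\cX(E).
\end{equation}

The derivative $Dh$ is the projection to $\omega$ of the measure $\varphi D_y1_E$. So
$|Dh|\le k\,dy+m$, where $m$ comes from the boundary over $L$, and
$k(y)=4|\tilde\nu-e_n|$ at the boundary point over $y\notin L$ (with $k=0$ if there is
none, or if $y\in L$). We have $\|k\|_{L^2}^2+m(\omega)\le C\cX(E)$. Let
$h_\ell=\rho_\ell*h$ be a mollification in $y$, and put
$K_\ell=\int_0^1\rho_{\tau\ell}\,d\tau$. Then $\|K_\ell\|_{L^1}=1$ and
$|h-h_\ell|\le\ell K_\ell*|Dh|$ a.e.\ in $\omega'$. Since also $|h-h_\ell|\le8a\le1$,
\[
|h-h_\ell|^2\le4\ell^2(K_\ell*k)^2+2\ell\,K_\ell*m .
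\]
Finally $h_\ell(y)$ is the integral of $g$ against a function in $C^1_0(\re^n)$, so
that $|h_\ell|\le C_{a,\ell}\|g\|_{H^{-1}}$. Combining this with \eqref{far} and
\eqref{near}, we obtain
\[
\cW(E)\le C(a^2+\ell a^{-2})\cX(E)+C_{a,\ell}\|g\|_{H^{-1}}^2 .
\]
Choosing first $a$ and then $\ell$ small proves \eqref{int}.
\end{prf}

\section{The proofs of the stability theorems}\label{Sec5}

\subsection{The relative energy inequality}
Let $(D_t,U)$ satisfy (R1), (R2) and the kinematic condition $V=U\cdot\nu$. We write
$\dot f=\pt_tf+(U\cdot\N)f$, so that $\dot d=0$ on $\Gm_t$. For a weak solution put
\[
v=w-\chi U,\qquad\bar v=\av v=u-\chi U,\qquad g=\chi-1_{D_t},\qquad
\cR=\cF-\cW,
\]
where $\cW(t)=\cW(\Om_t)=\int g\vt\,dx$. Then $v\in\cV(\Om_t)$,
$e(v)=e(w)-\chi e(U)$, and $J_v\subset J_w\cup\pt^*\Om_t$ up to an $\cH$-null set. By
\eqref{defect},
\begin{equation}\label{GF}
\av{\|v\|_2^2}\le2\cR,\qquad\av{\cG}\le C\cF .
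\end{equation}
By (W2), $\pt_tg+U\cdot\N g=-\dv\bar v$. As $g$ and $\bar v$ are integrable, for
every $q\in C^1_b([0,T]\times\re^n)$ we have
\begin{equation}\label{gq}
\Big[\int gq\,dx\Big]_0^t=\int_0^t\!\!\int\big(g\dot q+\bar v\cdot\N q\big)dx\,ds .
\end{equation}

\begin{prop}\label{rel}
There is a constant $C$, independent of $\mu$ and of the weak solution, such that for
a.e.\ $t\in(0,T)$
\begin{equation}\label{relin}
\begin{split}
\cR(t)+2\mu\int_0^t\av{\|e(v)\|_2^2}ds&\le\cR(0)+C\int_0^t\cR\,ds\\
&\hskip-2cm-\int_0^t\Big\langle\int\Big(2\mu e(U):e(v)
+(\dot U+\sg\N\dv\xi)\cdot v\Big)dx\Big\rangle ds .
\end{split}
\end{equation}
\end{prop}

\begin{prf}{Proposition \ref{rel}}
By the divergence theorem,
\[
\cR=\cE-\int u\cdot U\,dx+\int\chi\big(\tfrac12|U|^2-\sg\dv\xi\big)dx .
\]
We apply (W1) to the first term, (W3) with $\phi=U$, cut off at time $t$, to the
second, and (W2) to the third. For a.e.\ $t$ this gives
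\[
\cR(t)-\cR(0)\le\int_0^t\big(R_1+R_2+R_3+3\|\N U\|_\infty\fD\big)ds,
\]
where
\begin{align*}
R_1&=-\int\bar v\cdot\big(\pt_tU+(u\cdot\N)U\big)dx
=-\int\big(\bar v\cdot\dot U+\bar v\otimes\bar v:\N U\big)dx,\\
R_2&=-2\mu\Big\langle\int e(w):e(v)\,dx\Big\rangle
=-2\mu\Big\langle\|e(v)\|_2^2+\int e(U):e(v)\,dx\Big\rangle,\\
R_3&=-\sg\int_{\pt^*\Om_s}\nu\cdot\N U\nu\,d\cH
-\sg\int\chi\,(\pt_t+U\cdot\N)\dv\xi\,dx-\sg\int\bar v\cdot\N\dv\xi\,dx .
\end{align*}
It remains to bound the first two terms of $R_3$ by $C\sg\cX$. Since $\dv U=0$, we
have $(\pt_t+U\cdot\N)\dv\xi=\dv(\dot\xi-\N U\xi)$. These two terms are therefore
$-\sg$ times the integral over $\pt^*\Om_s$ of
\begin{equation}\label{surf}
\nu\cdot\N U(\nu-\xi)+\nu\cdot\dot\xi
=(\nu-\xi)\cdot\N U(\nu-\xi)
+(\nu-\xi)\cdot\big(\dot\xi+(\N U)^{\sf T}\xi\big)+\xi\cdot\dot\xi .
\end{equation}
The function $\dot d$ is of class $C^2$ in $x$ and vanishes on $\Gm_s$. Hence
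$\dot d=O(|d|)$ and $\N\dot d=a\N d+O(|d|)$ with $a$ bounded. It follows that
\[
\xi\cdot\dot\xi=\zeta\zeta'\dot d=O(\vt^2),\qquad
\dot\xi+(\N U)^{\sf T}\xi=\zeta'\dot d\,\N d+\zeta\N\dot d=a\xi+O(|\vt|).
\]
As $(\nu-\xi)\cdot\xi=(1-|\xi|^2)-(1-\xi\cdot\nu)$, \eqref{coer} shows that
\eqref{surf} is $O(1-\xi\cdot\nu)$.
\end{prf}

\subsection{Weak--strong stability}

\begin{prf}{Theorem \ref{thm2}}
Put
\[
f=\dot U-\dv T(U,P),\qquad M=T(U,P)+(\sg\dv\xi-\vt)I .
\]
The field $f$ is bounded and vanishes in $D_t$, and $M(t)$ is bounded in $C^1_b$. On
$\Gm_t$ we have $\dv\xi=H$ and $\vt=0$, so the boundary condition in \eqref{FNS} reads
$M\xi=0$.

We add \eqref{gq} with $q=\vt$ to \eqref{relin}. Since $|\dot\vt|\le C|\vt|$ and
$\tr e(v)=0$, we obtain
\[
\cF(t)+2\mu\int_0^t\av{\|e(v)\|_2^2}ds\le\cF(0)+C\int_0^t\cF\,ds
-\int_0^t\Big\langle I(M,v)+\int_{\Om_s\setminus D_s}f\cdot v\,dx\Big\rangle ds .
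\]
By Proposition \ref{key} and \eqref{GF}, the last average is bounded in absolute value
by
\[
C\av{\cG^{1/2}\big(\|v\|_2+\|e(v)\|_2\big)}\le\mu\av{\|e(v)\|_2^2}+C\cF .
\]
The function $\cF$ is bounded by (W1) and (W2), and Gronwall's inequality completes
the proof.
\end{prf}

\begin{prf}{Corollary \ref{cor}}
We have $\cF(0)=0$, hence $\cF=0$ a.e. Thus $\Om_t=D_t$, $u=\chi U$ and $\fD=0$. By
\eqref{defect}, $\lambda_t$ is a Dirac mass.
\end{prf}

\subsection{The inviscid limit}

\begin{prf}{Theorem \ref{thm3}}
All constants are now independent of $\mu$. Put $f=\dot U+\N P$ and
$q=P-\sg\dv\xi$. Then $f=0$ in $D_t$, and $q=0$ on $\Gm_t$ for all $t$. Since $\Gm_t$
moves with $U$, also $\dot q=0$ on $\Gm_t$. By smoothness,
$|f|+|q|+|\dot q|\le C|\vt|$. As $\dot U+\sg\N\dv\xi=f-\N q$, \eqref{gq} gives
\[
\Big|\int_0^t\!\!\int(\dot U+\sg\N\dv\xi)\cdot\bar v\,dx\,ds\Big|
\le C\cW(t)+C\cW(0)+C\int_0^t\cF\,ds .
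\]
For the viscous term we use \eqref{key1} with $M=e(U)$ and Young's inequality:
\begin{align*}
2\mu\Big|\int e(U):e(v)\,dx\Big|
&\le C\mu\big(\cG^{1/2}N+\|v\|_2+\|v\|_2^{1/2}\|e(v)\|_2^{1/2}\big)\\
&\le\mu\|e(v)\|_2^2+C\big(\cG+\|v\|_2^2+\mu^{3/2}\big).
\end{align*}
Hence \eqref{relin} and \eqref{GF} yield
\begin{equation}\label{e1}
\cF(t)\le C\big(\cF(0)+\mu^{3/2}\big)+C_1\cW(t)+C\int_0^t\cF\,ds .
\end{equation}

To absorb $\cW(t)$, apply \eqref{gq} to the solution $\psi$ of $\dot\psi=0$ with a
prescribed value $\psi(t)\in C_0^\infty$. Since
$\|\psi(s)\|_{H^1}\le C\|\psi(t)\|_{H^1}$, we find
\[
\|g(t)\|_{H^{-1}}\le C\|g(0)\|_{H^{-1}}+C\int_0^t\|\bar v\|_2\,ds .
\]
Proposition \ref{interp} with $\ep=\sg/(2C_1)$ now gives
\[
C_1\cW(t)\le\tfrac12\cF(t)+C\cF(0)+C\int_0^t\cF\,ds .
\]
We insert this into \eqref{e1} and apply Gronwall's inequality. The bound for
$|\Om_t\triangle D_t|=\|g(t)\|_1$ follows from Proposition \ref{interp}.
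\end{prf}

\section{Appendix}

\subsection{Solenoidal extension}
Let $(D_t,U,P)$ be a smooth solution on $[0,T]$ with
$\re^n\setminus\overline{D_t}$ connected. We check (R2). Extend $U$ and $P$ smoothly,
with support in a large ball $B$. In the connected smooth domain
$O_t=B\setminus\overline{D_t}$, the function $\dv U$ has mean zero and vanishes to
infinite order at the boundary. Choose a smooth family of diffeomorphisms
$\overline{O_0}\to\overline{O_t}$. The Piola transform turns the equation
$\dv W=\dv U$ in $O_t$ into a divergence equation in $O_0$, which we solve by the
Bogovskii operator. This operator is linear, and for every $m$ it maps the functions of
mean zero in $H^m_0(O_0)$ boundedly into $H^{m+1}_0(O_0)$
(\cite[Section III.3]{Ga}). Hence $W$, extended by zero, is smooth in $(t,x)$, and
$U-W$ is the required extension.

\subsection{Non-uniqueness without surface tension}

\begin{prf}{Proposition \ref{prop0}}
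For $\sg=0$, the disc $B_R(0)$ with $U=(-x_2,x_1)$ and $P=(|x|^2-R^2)/2$ is a
stationary solution for every $R>0$. We cut the unit disc along $|x|=1/2$ and let the
inner disc rotate rigidly.

On the annulus $1/2<|x|<1$ the initial velocity has zero strain, so it is compatible
with the boundary condition. By \cite{So77}, \cite{SS} there is a unique local strong
solution with these data and zero traction on both circles. By uniqueness it is
invariant under rotations. Thus it occupies an annulus $R_1(t)<r<R_2(t)$, $r=|x|$, and
its radial velocity is $c(t)/r$ with $c(0)=0$. On both circles $p=-2\mu c/r^2$. Let
$u_\theta$ be the azimuthal velocity, which equals $r$ at $t=0$. Integrating the radial
momentum equation in $r$ gives
\[
c'(t)\log\frac{R_2}{R_1}=\int_{R_1}^{R_2}\frac{u_\theta^2}r\,dr+O(|c|+c^2).
\]
The right hand side tends to $3/8$ as $t\to0$. Hence $c(t)>0$ and $R_1(t)>1/2$ for small
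$t>0$.

The annulus and the inner disc are therefore disjoint for small $t>0$. Each satisfies
the distributional equations and the energy equality, and so does their union. The union
is a weak solution with $\fD=0$. It has the initial data of the rotating unit disc, but
$\Om_t\ne B_1(0)$.
\end{prf}

\end{document}
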